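# The classification of FA-presentable abelian groups, and Rabin's question on the real field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every automatic presentation of an abelian group becomes a positional numeration system after a regular recoding. From this we classify the FA-presentable abelian groups and the FA-presentable torsion-free groups, and we prove that isomorphism of FA-presentable abelian groups is decidable. The same method shows that the order is regular in every automatic presentation of $(\mathbb Z,+)$, that $(\mathbb Q,+)$ is not tree-automatic, and that the real field is not $\omega$-tree-automatic.

## 1. Introduction

A central problem about automatic structures [13, 14] is to classify the FA-presentable members of a natural class. Cain and Ruškuc [5] treat several classes over a one-letter alphabet, where a structure is a finite seed propagated periodically. Over one letter, FA-presentable groups are finite. We solve the problem for abelian groups and for torsion-free groups over arbitrary alphabets.

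### Previous results

- A finitely generated group is FA-presentable exactly when it is virtually abelian (Oliver and Thomas [23]). Every finitely generated subgroup of an FA-presentable group is virtually abelian (Nies and Thomas [22]).
- FA-presentable abelian groups have finite torsion-free rank (Khoussainov, Nies, Rubin and Stephan [15]). Nies and Semukhin [20] constructed indecomposable examples of higher rank. See [19] for a survey.
- Tsankov [26] used Freiman's theorem to show that $\mathbb Q$ is not FA-presentable. Braun and Strüngmann [4] extended this: a torsion-free FA-presentable abelian group is an extension of some $\mathbb Z^r$ by a finite sum of Prüfer groups. Continuum many groups satisfy this necessary condition, and only countably many are FA-presentable.
- Isomorphism is undecidable even for automatic equivalence relations (Kuske, Liu and Lohrey [17]). Nies and Stephan [21] record the case of abelian groups as open.

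### New results

Write $\mathbb Z_p\subset\mathbb Q_p$ for the $p$-adic integers and numbers. A group is **of algebraic type** if it is isomorphic to

$$\{x\in\mathbb Z[1/N]^r:\ A_px\in\mathbb Z_p^{m_p}\text{ for each prime }p\mid N\},\tag{1}$$

where $N\ge1$, $r\ge 0$, and each $A_p$ is an $m_p\times r$ matrix over $\mathbb Q_p$ whose entries are algebraic over $\mathbb Q$.

**Theorem A.** *For an abelian group $G$ the following are equivalent.*

1. *$G$ is FA-presentable.*
2. *$G\cong M/F$, where $M$ is a finitely generated $\mathbb Z[t]$-module with $\dim_{\mathbb Q}M\otimes\mathbb Q<\infty$, and $F$ is a finitely generated subgroup.*
3. *$G\cong B\oplus C\oplus H$, where $B$ is countable of finite exponent, $C$ is a finite direct sum of Prüfer groups, and $H$ is of algebraic type.*

For example, let $\alpha\in\mathbb Z_p$. The group $\{(x,y)\in\mathbb Z[1/p]^2:x-\alpha y\in\mathbb Z_p\}$ is FA-presentable exactly when $\alpha$ is algebraic (see (P3) in §6).

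**Theorem B.** *A virtually torsion-free group is FA-presentable if and only if it has a finite-index subgroup of algebraic type.*

**Theorem C.** *It is decidable whether two FA-presentations of abelian groups present isomorphic groups.*

The next theorem answers a question from the study of intrinsically regular relations; see [16, 11].

**Theorem D.** *The usual order is regular in every FA-presentation of $(\mathbb Z,+)$.*

Our method does not use the small-doubling estimates behind [26, 4], so it also applies to trees.

**Theorem E.** *If $G$ is a tree-automatic abelian group, then $G\otimes\mathbb Z[1/N]$ is a free $\mathbb Z[1/N]$-module for some $N\geq1$. In particular, $\mathbb Q$ and $\mathbb Q/\mathbb Z$ are not tree-automatic.*

Rabin asked whether the real field can be interpreted in the monadic second-order theory of the binary tree, that is, whether it is $\omega$-tree-automatic (see [1]). Abu Zaid, Grädel and Kaiser [2] excluded presentations by infinite words, and [1] excludes these even with advice. To my knowledge the question for trees has remained open.

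**Theorem F.** *No ordered field is $\omega$-tree-automatic, even if elements may have many representatives. In particular, $(\mathbb R,+,\cdot)$ is not $\omega$-tree-automatic.*

All six theorems rest on the counting lemma of §3.

## 2. Conventions

Let $k\in\{1,2\}$, and let $\mathbb T=\{1,\dots,k\}^*$ be the set of *positions*, with root $\varepsilon$. A *labelling* maps $\mathbb T$ to a finite alphabet $\Sigma$ containing a blank $\square$. It is *finite* if it is blank almost everywhere. A tuple of labellings is a labelling over a product alphabet. For $k=1$ we identify $\mathbb T$ with $\mathbb N$ and finite labellings with padded words. The length $\ell(x)$ is then the least position from which $x$ is blank.

A relation on finite labellings and positions is *regular* if it is definable in weak monadic second-order logic on $\mathbb T$ with its successor functions. Equivalently, and effectively, it is recognized by a finite automaton. A deterministic bottom-up automaton assigns a state $q(s)$ to each finite labelling $s$, with
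$$q(a(s_1,\dots,s_k))=\delta(a,q(s_1),\dots,q(s_k)).$$
Here $a(s_1,\dots,s_k)$ has root label $a$ and subtrees $s_i$. We assume that every state is attained, and write $q_\square$ for the state of the blank labelling.

A *presentation* of a structure is a surjection $\nu$ onto it from a regular set $X$ of finite labellings, such that equality and the basic relations and operations pull back to regular relations. The structure is *FA-presentable* if $k=1$, and *tree-automatic* if $k=2$. Allowing arbitrary labellings and full monadic second-order logic, with $k=2$, gives the *$\omega$-tree-automatic* structures.

Every regular equivalence relation on finite labellings has a regular set of representatives. For words, take length-lexicographic minima; for trees, see [6, 18]. So when analysing a presentation by finite labellings, we assume $\nu$ is bijective and identify $X$ with the structure.

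A *context at $w$* is a labelling $c$ of $\mathbb T\setminus w\mathbb T$, finite except in §9. Inserting a labelling $s$ at $w$ gives $c[s]$.

We recall the **rank bound** [15, 22]: *in an FA-presentable group, the ranks of free abelian subgroups are bounded.* By pumping, $\ell(xy)\le\max(\ell(x),\ell(y))+c$ for a constant $c$. In a subgroup $\mathbb Z^r$, the $2^{rm}$ elements with coordinates in $[0,2^m)$ therefore have length at most $cm+O(1)$ as $m\to\infty$. Hence $r\le c\log_2|\Sigma|$.

## 3. The rectangle lemma

Regard a $j$-ary relation on $U\times V$ as a subset of $U^j\times V^j$. A *rectangle* is a set $R\times R'$ with $R\subseteq U^j$ and $R'\subseteq V^j$.

If labellings are cut into a context and a subtree at $w$, a relation recognized with $K$ states is a union of at most $K$ rectangles, one for each state at $w$. This bound does not depend on $w$.

**Lemma 1.** *For every $K\ge1$ there are $m,n\geq2$ with the following property. Let $X\subseteq U\times V$, and let $\nu$ map $X$ onto an abelian group. Suppose that the relations $\nu x=\nu y$ and $\nu x+\nu y=\nu z$ are each a union of at most $K$ rectangles. Let $(u_i,v_j)\in X$ for all $1\le i\le m$ and $1\le j\le n$, and put $x_{ij}=\nu(u_i,v_j)$. Then there are $i\ne i'$ and $j\ne j'$ with*
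$$x_{ij}+x_{i'j'}=x_{ij'}+x_{i'j}.$$

*Proof.* If $g=\nu(u,v)$, call $u$ a *left part* and $v$ a *right part* of $g$. We make two observations.

(a) Given $u,u'$, there is a set of at most $K$ elements of $U$ that contains a left part of $g+g'$ whenever $g,g'$ have left parts $u,u'$. Indeed, for each rectangle $R\times R'$ of addition choose, if possible, one $u''$ with $(u,u',u'')\in R$. If a triple representing $(g,g',g+g')$ with first left parts $u,u'$ lies in this rectangle, its third left part can be replaced by $u''$. The same holds for right parts.

(b) At most $K$ elements have both a given left part $u$ and a given right part $v$. Indeed, suppose $g=\nu(u,v')=\nu(u',v)$ and $h=\nu(u,v'')=\nu(u'',v)$, with both equalities in the same rectangle. Then $\nu(u,v'')=\nu(u',v)$, so $h=g$.

Choose $n$ with $n!>K^{2n-1}$, and put $m=(n!)^2$. Fix $(i_1,\dots,i_n)\in\{1,\dots,m\}^n$ and consider the sums
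$$z_\sigma=\sum_{l=1}^n x_{i_l,\sigma(l)}\qquad(\sigma\in S_n).$$
Add the terms in order of $l$. By (a), every $z_\sigma$ has a left part in one set of size at most $K^{n-1}$, independent of $\sigma$. Adding them in order of $\sigma(l)$ gives the same conclusion for right parts. By (b), the $z_\sigma$ take at most $K^{2n-1}$ values. So $z_\sigma=z_\tau$ for some $\sigma\ne\tau$.

There are $m^n$ tuples and fewer than $m$ pairs $\sigma\neq\tau$. Hence one pair serves for more than $m^{n-1}$ tuples. Choose $l$ with $j=\sigma(l)\ne\tau(l)=j'$. Two of these tuples differ only in coordinate $l$, where they have entries $i\ne i'$. Subtracting their equations $z_\sigma=z_\tau$ gives $x_{ij}-x_{i'j}=x_{ij'}-x_{i'j'}$. ∎

## 4. Digits and carries

Let $X$ be a word or tree presentation of an abelian group $G$.

**Proposition 2.** *There are a finite alphabet $\Delta\ni\square$, a regular injection $x\mapsto\hat x$ from $X$ to finite $\Delta$-labellings, and elements $g_w(a)\in G$ with $g_w(\square)=0$, such that*
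$$x=\sum_{w\in\mathbb T}g_w(\hat x(w))\qquad(x\in X).$$
*Each map $w\mapsto g_w(a)$ is regular. For words, all these data are computable.*

*Proof.* Put $\operatorname{dom}c=\{s:c[s]\in X\}$. For contexts $c,c'$ with the same position and domain, define an equivalence relation on that domain by
$$s\equiv_{c,c'}s'\iff c[s]-c'[s]=c[s']-c'[s'].$$
For given $c,c'$, this depends only on the state of $(s,s,s',s')$ in a fixed automaton for the relation $x_1-x_2=x_3-x_4$. So only finitely many relations $\equiv_{c,c'}$ occur, over all positions, and each is regular. Taking $c=c'$ shows the same for the domains.

Write $c\sim c'$ if $c,c'$ have the same position and domain and $\equiv_{c,c'}$ has finite index. The last condition says that $c[s]-c'[s]$ takes finitely many values, so $\sim$ is an equivalence relation. It is regular, since it says that $\equiv_{c,c'}$ belongs to a fixed finite list of regular relations.

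*The number of $\sim$-classes at a position is bounded independently of the position.* Otherwise, take $m,n$ from Lemma 1. Ramsey's theorem gives $m$ contexts with a common position and domain, all pairs of which determine the same relation $\equiv$ of infinite index. Together with $n$ pairwise inequivalent subtrees, they contradict Lemma 1.

Choose a regular set of representatives for $\sim$. At each position, order the representatives by their labels at the lexicographically first place where they differ. This gives a bounded regular numbering $\kappa(c)$ of the classes at each position.

Take one bottom-up automaton whose state determines membership in every domain and in every class of every finite-index relation $\equiv_{c,c'}$. If $c\sim c'$, $s\in\operatorname{dom}c$ and $q(s)=q(s')$, then
$$c[s]-c[s']=c'[s]-c'[s'].\tag{2}$$
For each state $q$, fix a labelling $s_q$ with that state, taking $s_{q_\square}$ blank.

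Given $x\in X$, let $q_w$ be the state of its subtree at $w$. Let $T(x)$ be the smallest prefix-closed set containing the root and all nonblank positions. Visit $T(x)$ in post-order, replacing the current subtree at $w$ by $s_{q_w}$. All intermediate labellings lie in $X$, and the step at $w$ is
$$c_w[a(s_{q_{w1}},\dots,s_{q_{wk}})]\ \longmapsto\ c_w[s_{q_w}],\qquad a=x(w).$$
Here $c_w$ is the context of $x$ at $w$, with the subtree at each left sibling $v$ of a prefix of $w$ replaced by $s_{q_v}$. So $c_w$ is a regular function of $(x,w)$. Define
$$\hat x(w)=(\kappa(c_w),x(w),q_{w1},\dots,q_{wk})\quad\text{for }w\in T(x),$$
and $\hat x(w)=\square$ elsewhere. The map $x\mapsto\hat x$ is regular and injective.

By (2), the old value minus the new value at this step depends only on $w$ and $\hat x(w)$. Call it $g_w(\hat x(w))$. At the root, add to it the value of the final labelling $s_{q_\varepsilon}$, which $\hat x(\varepsilon)$ also determines. Put $g_w(a)=0$ if $a$ is blank or never occurs at $w$. The sum telescopes to $x$, and the definition of $g_w(a)$ shows that it is regular in $w$.

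For words, one can decide which of the finitely many candidate relations occur as $\equiv_{c,c'}$, and which have finite index. The bound on the number of classes is found by testing successive values. So the construction is effective. ∎

From now on, replace $X$ by its image under this recoding. This does not change which relations on $G$ are regular.

Take a bottom-up automaton for the relation $x+y=z$, with state set $Q$. Let $Q_w$ be the set of states that occur at $w$ in accepted triples. Then
$$Q_{wi}=\{q_i:\ \delta(b,q_1,\dots,q_k)\in Q_w\text{ for some }b\text{ and some }q_j\ (j\ne i)\}.$$
So $Q_{wi}$ is determined by $Q_w$ and $i$. For words, the sequence $(Q_n)$ is therefore ultimately periodic.

For $b=(a,a',a'')\in\Delta^3$, write $g_w(b)=g_w(a)+g_w(a')-g_w(a'')$. For each $q\in Q$, fix a finite $\Delta^3$-labelling $z_q$ with state $q$, blank for $q_\square$. Define the *carry*
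$$g_w(q)=\sum_v g_{wv}(z_q(v)).$$
This is a fixed finite sum of regular functions of $w$, so it is regular.

If $q\in Q_w$, then *every* labelling with state $q$ gives the same sum at $w$. Indeed, one context completes all these labellings to accepted triples, and an accepted triple has total sum zero. Hence
$$g_w(q)=g_w(b)+\sum_i g_{wi}(q_i)\quad\text{if }q=\delta(b,q_1,\dots,q_k)\in Q_w,\tag{3}$$
$$g_\varepsilon(q)=0\quad\text{if }q\in Q_\varepsilon.\tag{4}$$

Let $\Phi$ be the free abelian group on symbols $[w,e]$, where $w\in\mathbb T$ and $e\in(\Delta\setminus\{\square\})\sqcup(Q\setminus\{q_\square\})$. Set $[w,\square]=[w,q_\square]=0$. Let $R\le\Phi$ be generated by the relators obtained from (3) and (4) by writing $[w,e]$ for $g_w(e)$. Define a homomorphism $\pi:\Phi\to G$ and a function $\sigma:G\to\Phi$ by
$$\pi[w,e]=g_w(e),\qquad \sigma(x)=\sum_w[w,x(w)].$$

**Lemma 3.** *The function $\sigma$ induces an embedding of groups $G\to\Phi/R$. The kernel of $\pi$ is generated by $R$ and the elements $\rho(w,e)=[w,e]-\sigma(g_w(e))$.*

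*Proof.* We have $\pi(R)=0$ and $\pi\sigma=\mathrm{id}$. Summing the relators (3) over the run on $(x,y,x+y)$ and using (4) gives $\sigma(x)+\sigma(y)-\sigma(x+y)\in R$. So $\sigma$ is a homomorphic section of $\pi:\Phi/R\to G$. The kernel of this map is the image of $1-\sigma\pi$. ∎

## 5. First consequences

### Proof of Theorem D

Let $G=\mathbb Z$ and $k=1$. The *residual* of a word $u$ is $\{v:uv\in X\}$. There are finitely many residuals. Choose $P\geq1$ such that $Q_P=Q_{2P}$ and the words of lengths $P,2P,3P,\dots$ give the same set of residuals. When $|u|$ is a positive multiple of $P$, let $\bar u$ be the least word of length $P$ with the same residual as $u$.

Define $f:\mathbb Z\to\mathbb Z$ by shifting the digits:
$$f(x)=\sum_n g_{n+P}(x(n)).$$
Suppose the triple $(x,y,x+y)$ has letters $b_n$ and has state $q$ at position $P$. Since $q\in Q_P=Q_{2P}$,
$$f(x)+f(y)-f(x+y)=\sum_{n<P}g_{n+P}(b_n)+g_{2P}(q).$$
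The right side takes finitely many values. So $f$ is within bounded distance of the homomorphism $x\mapsto\lim_i2^{-i}f(2^ix)$, which is $x\mapsto\beta x$ for some real $\beta$.

For $x=uv\in X$ with $|u|=2P$, put $\theta x=\bar uv\in X$. In $x-f(\theta x)$ the contributions of $v$ cancel, so this difference is bounded. Thus, for some constant $C$,
$$|x-\beta\cdot\theta x|\le C\qquad(x\in\mathbb Z).$$
In particular $\beta\ne0$. Choose $\ell_0\ge2P$ such that $\ell(y)>\ell_0$ implies $|\beta y|>C$. If $\ell(x)>\ell_0+P$, then $\ell(\theta x)=\ell(x)-P>\ell_0$. Hence $\operatorname{sgn}x=\operatorname{sgn}\beta\cdot\operatorname{sgn}\theta x$.

Write such an $x$ as $uv$, with $|u|=(m+1)P$ and $\ell_0-P<\ell(v)\le\ell_0$. Then $\theta^mx=\bar uv$, so
$$\operatorname{sgn}x=(\operatorname{sgn}\beta)^m\operatorname{sgn}(\bar uv).$$
This depends only on the parity of $m$, the residual of $u$, and the word $v$, which has bounded length. So the positive integers form a regular set, and the order is regular. ∎

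### Proof of Theorem E

We prove a form of generic freeness for $U=\Phi/R$.

Let $U_w$ be the abelian group presented by the symbols and the relators (3) at positions in $w\mathbb T$. Let $B_w\le U_w$ be generated by the symbols at $w$. Let $B'_w\le U_w$ be generated by those at $w$ and its children. The finitely generated group $B'_w/B_w$ depends, up to isomorphism, only on $Q_w$.

List the positions in breadth-first order as $w_0,w_1,\dots$. Let $U^j\le U$ be generated by the symbols at the root and at the children of $w_0,\dots,w_{j-1}$. For $w=w_j$, these include the symbols at $w$ but none strictly below $w$.

The relators (3) at positions in $w\mathbb T$ involve only symbols in $w\mathbb T$. No other relator involves a symbol strictly below $w$. So $U_w/B_w$ is a direct summand of $U/U^j$, and
$$U^{j+1}/U^j\cong B'_w/B_w.$$

Choose $N$ that annihilates the torsion of $U^0$ and of the finitely many groups $B'_w/B_w$. Then $U\otimes\mathbb Z[1/N]$ is the union of a chain with free first term and free successive quotients, so it is free. By Lemma 3 it contains $G\otimes\mathbb Z[1/N]$. Submodules of free modules over a principal ideal domain are free. ∎

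### A periodic presentation

**Proposition 4.** *From an FA-presentation of an abelian group $G$, one can compute a finitely presented $\mathbb Z[t]$-module $M$ and a finitely generated subgroup $F$ with $G\cong M/F$.*

*Proof.* For each $e$, the pairs $(1^n,g_n(e))$ are accepted by an automaton reading left to right. Let $h$ bound the numbers of states of these automata. Choose a positive multiple $P$ of $h!$ with $Q_{n+P}=Q_n$ for $n\ge P$.

Fix $e$ and $0\le j<P$. The run for $n=P+j$ has a loop within its first $h$ letters. Pumping it shows that, up to trailing blanks,
$$g_{mP+j}(e)=\alpha'\beta'^{\,1+(m-1)P/|\beta'|}\gamma'\qquad(m\geq 1),$$
where $|\alpha'\beta'|\le h$ and $\beta'$ is nonempty. Regrouping gives words $\alpha,\beta,\gamma$ with $|\alpha|=|\beta|=P$ and
$$g_{mP+j}(e)=\alpha\beta^{m-2}\gamma\qquad(m\ge2).$$

Make $\Phi$ a free $\mathbb Z[t]$-module of finite rank by setting $t[n,e]=[n+P,e]$. For a word $u$, write $\langle u\rangle=\sum_n[n,u(n)]$. For $m\ge2$, the element $\rho_m=\rho(mP+j,e)$ is
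$$\rho_m=t^m[j,e]-\langle\alpha\rangle-\sum_{i=1}^{m-2}t^i\langle\beta\rangle-t^{m-1}\langle\gamma\rangle.$$
Hence $\rho_{m+1}-\rho_m=t^{m-2}(\rho_3-\rho_2)$.

Let $M$ be the quotient of $\Phi$ by the submodule generated by the relators (3) at positions $P\le n<2P$ and by the elements $\rho_3-\rho_2$, for all $e,j$. Let $F\le M$ be the subgroup generated by the relators (4), the relators (3) at positions $n<P$, and the elements $\rho(n,e)$ with $n<3P$. By Lemma 3, $M/F=\Phi/\ker\pi\cong G$. ∎

By the rank bound, $G\otimes\mathbb Q$ is finite-dimensional, and hence so is $M\otimes\mathbb Q$. This proves $1\Rightarrow2$ in Theorem A.

## 6. The classification

### 6.1. The $p$-adic invariants

We recall the classical description of torsion-free groups of finite rank, due to Kurosh, Malcev and Derry; see [8].

Let $V$ be a finite-dimensional rational vector space, and put $V_p=V\otimes\mathbb Q_p$. A *lattice* is a finitely generated subgroup spanning $V$. For a subgroup $H$ spanning $V$, put $H_p=H\otimes\mathbb Z_p\subseteq V_p$. Let $D_p(H)$ be the largest $\mathbb Q_p$-subspace of $H_p$. Call $H$ *minimax* if $H\subseteq\mathbb Z[1/N]\Lambda$ for some $N$ and some lattice $\Lambda$.

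For a lattice $\Lambda\subseteq H$ we have $V/\Lambda=\bigoplus_pV_p/\Lambda_p$. So $H=\{x\in V:x\in H_p\text{ for all }p\}$, and the modules $H_p\supseteq\Lambda_p$ can be prescribed independently. Each $H_p$ is closed. By compactness, a closed unbounded $\mathbb Z_p$-submodule contains a line, so $H_p/D_p(H)$ is finitely generated. Thus a minimax group $H$ contains a lattice $\Lambda$ such that
$$H_p=\Lambda_p+D_p(H)\ \text{ for all }p,\qquad D_p(H)=0\ \text{ for almost all }p.\tag{5}$$

This has three consequences.

**(P1)** Minimax groups in $V$ with the same spaces $D_p$ are commensurable. If all $D_p(H)$ vanish, then $H$ is finitely generated.

**(P2)** Images of a minimax group under rational linear maps $\psi$, and its intersections with rational subspaces $W$, are minimax in their spans. Moreover, $D_p(\psi H)=\psi D_p(H)$ and $D_p(H\cap W)=D_p(H)\cap W_p$.

**(P3)** $H$ is of algebraic type if and only if it is minimax and each $D_p(H)$ is spanned by vectors with algebraic coordinates in a basis of $V$.

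For (P3), note that $D_p=\ker A_p$ in (1). Conversely, take coordinates from a basis of $\Lambda$ in (5). Linear algebra over the discrete valuation ring $\mathbb Z_p\cap\overline{\mathbb Q}$ gives an algebraic matrix $A_p$ with kernel $D_p$ and $A_p\Lambda_p=\mathbb Z_p^{m_p}$.

Now let $t\in\operatorname{End}V$. Factor its characteristic polynomial over $\mathbb Q_p$ as $\chi^+\chi^0$, where $\chi^+$ is monic and collects the roots with $|\lambda|_p>1$. Both factors have algebraic coefficients. The kernels of $\chi^+(t)$ and $\chi^0(t)$ give a decomposition $V_p=V_p^+\oplus V_p^0$. On $V_p^0$ the powers of $t$ are bounded, and on $V_p^+$ we have $t^{-n}\to0$.

**Lemma 5.** *For any lattice $\Lambda$, the group $M=\mathbb Z[t]\Lambda$ is of algebraic type, and $D_p(M)=V_p^+$.*

*Proof.* Clearing the denominators of $t$ shows that $M$ is minimax. The projection of $M_p$ to $V_p^0$ is bounded, so $D_p(M)\subseteq V_p^+$. If $v\in V_p^+$, then $t^{-n}v\in\Lambda_p$ for large $n$, so $v\in M_p$. Now apply (P3). ∎

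### 6.2. Proof of $2\Rightarrow3$

Let $T$ be the torsion subgroup of $M$. It is a submodule of a Noetherian module, so $eT=0$ for some integer $e\ge1$. In $V=M\otimes\mathbb Q$, the image $\bar M=M/T$ has the form $\mathbb Z[t]\Lambda$. Let $\bar F$ be the image of $F$.

Let $G_0$ be the torsion subgroup of $G$. Then $H=G/G_0$ is the image of $\bar M$ in $V/\mathbb Q\bar F$. It is of algebraic type by Lemma 5, (P2) and (P3).

The quotient of $G_0$ by the image of $T$ is
$$(\bar M\cap\mathbb Q\bar F)/\bar F.\tag{6}$$
This embeds in $\mathbb Z[1/N]\bar F/\bar F$ for some $N$. So it is the direct sum of a finite group and finitely many Prüfer groups. The group $eG_0$ is a quotient of (6). Hence, for some $e'\geq1$, the group $C=e'G_0$ is a finite sum of Prüfer groups.

Divisible subgroups and bounded pure subgroups are direct summands [8]. Splitting off first $C$ and then $B\cong G_0/C$ gives $G\cong B\oplus C\oplus H$. ∎

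### 6.3. Proof of $3\Rightarrow1$

By Prüfer's theorem, $B$ is a finite direct sum of groups $(\mathbb Z/n)^{(\kappa)}$ with $\kappa\le\omega$. These are presented by digitwise addition. The Prüfer $p$-group is presented by base-$p$ fractions modulo 1. FA-presentability is preserved by finite products, so it remains to treat $H$.

The bounded-carry argument in the next proof follows a standard pattern for numeration systems; compare [7].

**Lemma 6.** *The group $M=\mathbb Z[t]\Lambda\subseteq V$ has an FA-presentation in which every relation*
$$f_1x_1+\dots+f_jx_j\in F\tag{7}$$
*is regular, where the $f_i\in\operatorname{End}V$ commute with $t$ and $F\le V$ is finitely generated.*

*Proof.* We first make $t$ a contraction for a fixed norm on $V\otimes\mathbb R$. Let $d$ be the degree of its minimal polynomial. The integer span of $1,t,\dots,t^{d-1}$ is cocompact in the real algebra generated by $t$. So there are $a>b\ge d$ and an integer polynomial $h$ of degree less than $d$ such that $t'=t^a-t^b-h(t)$ has operator norm at most $1/2$.

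Since $t'$ is a monic polynomial in $t$, we have $M=\mathbb Z[t']\sum_{i<a}t^i\Lambda$. Anything that commutes with $t$ commutes with $t'$. So we may assume $\|t\|\le1/2$.

Choose $m\geq1$ with $mt\Lambda\subseteq\Lambda$, and a set of *digits*, including 0, that represents $\Lambda/m\Lambda$. Reduce coefficients from the top down, using $t^nm\lambda=t^{n-1}(mt\lambda)$. This writes every element of $M$ as a finite sum
$$\lambda+\sum_{n\ge1}t^nd_n,\qquad\lambda\in\Lambda,\quad d_n\text{ digits}.$$
Encode the coordinates of $\lambda$ in signed binary, and put the digits on a further track.

Relation (7) becomes $y+\sum_i f_i\lambda_i\in F$. Here $y=\sum_{n\geq 1}t^nc_n$, where $c_n$ lies in a fixed finite set and is determined by the digits at position $n$. The vector $y$ has bounded norm. If (7) holds, then $y$ also lies in the discrete group $F+\sum_i f_i\Lambda$. So only finitely many $y$ matter. For each of them, the condition on the $\lambda_i$ is definable in Presburger arithmetic, and hence regular.

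It remains to recognize the equation $\sum t^nc_n=y$ for fixed $y$. Put $c_0=0$. The equation holds exactly when there is an eventually zero sequence with $\kappa_0=y$ and $\kappa_n=c_n+t\kappa_{n+1}$. In that case
$$\kappa_n=\sum_{i\ge n}t^{i-n}c_i,\qquad t^n\kappa_n=y-\sum_{i<n}t^ic_i.$$
By the first formula, $\kappa_n$ has bounded real norm and lies in a fixed group $\mathbb Z[1/N]\Lambda$. For $p\mid N$, apply the ultrametric inequality. The first formula bounds the $V_p^0$-component of $\kappa_n$, and the second bounds its $V_p^+$-component. So the $\kappa_n$ have bounded denominators and lie in a fixed finite set. An automaton with this set of states checks the recurrence.

Equality and addition are instances of (7). ∎

**Proposition 7.** *A group $H$ of algebraic type has an FA-presentation in which every endomorphism of $H$ is regular.*

*Proof.* Let $V=H\otimes\mathbb Q$ and $D_p=D_p(H)$. For each $p$ with $D_p\ne0$, choose a number field $K^{(p)}\subset\mathbb Q_p$ such that
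$$W^{(p)}=D_p\cap(V\otimes K^{(p)})$$
spans $D_p$. The inclusion in $\mathbb Q_p$ determines a prime $\mathfrak p$ of $K^{(p)}$. Let $\alpha_p$ be the inverse of a generator of a principal positive power of $\mathfrak p$. Then $\alpha_p$ is integral at every finite place except $\mathfrak p$, where it is not.

Consider the rational vector space $\tilde V=V\oplus\bigoplus_pW^{(p)}$. Let $t$ act as 0 on $V$ and as $\alpha_p$ on $W^{(p)}$. Define $\psi:\tilde V\to V$ to be the identity on $V$ and $\mathrm{id}\otimes\operatorname{Tr}_{K^{(p)}/\mathbb Q}$ on $W^{(p)}$.

The algebra $K^{(p)}\otimes\mathbb Q_p$ is the product of the completions above $p$. Its $\mathfrak p$-factor is $\mathbb Q_p$, on which the trace is the identity. By the choice of the $\alpha$'s, the space $\tilde V_p^+$ is the $\mathfrak p$-component of $W^{(p)}\otimes_{\mathbb Q}\mathbb Q_p$. So $\psi$ maps $\tilde V_p^+$ isomorphically onto $D_p$. At the remaining primes both spaces are zero.

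Take a lattice $\tilde\Lambda\subset\tilde V$ and put $M=\mathbb Z[t]\tilde\Lambda$. By Lemma 5, (P1) and (P2), $\psi M$ is commensurable with $H$. Scale $\tilde\Lambda$ so that $\psi M\subseteq H$. Then add to $\tilde\Lambda$ finitely many elements of $H\subseteq V\subseteq\ker t$, so that $\psi M=H$.

By (P2), all the spaces $D_p$ of $F=M\cap\ker\psi$ vanish. So $F$ is finitely generated, and Lemma 6 gives an FA-presentation of $H\cong M/F$.

An endomorphism $f$ of $H$ extends to $V$ and preserves each $D_p$. So it acts $K^{(p)}$-linearly on each $W^{(p)}$. This gives $\tilde f\in\operatorname{End}\tilde V$ that commutes with $t$ and satisfies $\psi\tilde f=f\psi$. Choose $m\geq1$ with $m\tilde f\tilde\Lambda\subseteq\tilde\Lambda$. For $x,y\in M$, we have $\psi y=f\psi x$ if and only if $my-m\tilde fx\in F$. This relation is regular by Lemma 6. ∎

This completes the proof of Theorem A.

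## 7. Proof of Theorem B

Suppose $\Gamma$ has a finite-index subgroup of algebraic type. Its normal core $H$ is also of algebraic type, by (P3). In terms of a finite transversal, multiplication in $\Gamma$ is given by addition in $H$, finitely many automorphisms of $H$, and finitely many constants. So $\Gamma$ is FA-presentable by Proposition 7.

Conversely, let $\Gamma$ be FA-presentable, with a torsion-free subgroup $\Gamma_0$ of finite index. By [22] and the rank bound, there is an $r$ such that every finitely generated $S\le\Gamma_0$ has a normal subgroup $\mathbb Z^s$ of finite index with $s\le r$. Let $A(S)$ be its centralizer in $S$.

By Schur's theorem, a torsion-free group whose centre has finite index is abelian. So $A(S)$ is abelian. The finite group $S/A(S)$ embeds in $\mathrm{GL}_s(\mathbb Z)$. By Minkowski's lemma, its order divides $e=|\mathrm{GL}_r(\mathbb F_3)|$. Thus $A(S)$ has index at most $e$ and contains all $e$-th powers of elements of $S$.

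Let $Z$ be the centralizer in $\Gamma_0$ of $\{y^e:y\in\Gamma_0\}$. Suppose $x_0,\dots,x_e\in\Gamma_0$ lie in distinct cosets of $Z$. For $i\ne j$, choose $y_{ij}\in\Gamma_0$ such that $y_{ij}^e$ does not commute with $x_i^{-1}x_j$. Let $S$ be generated by all the $x_i$ and $y_{ij}$. Some $x_i^{-1}x_j$ with $i\neq j$ lies in $A(S)$, a contradiction. So $Z$ has finite index.

Every finitely generated $S\le Z$ has the central subgroup $\{a^e:a\in A(S)\}$ of finite index. Hence $Z$ is abelian, again by Schur's theorem.

Let $A$ be the normal core of $Z$ in $\Gamma$, and let $m$ be its index. Since $A$ is torsion-free abelian of finite rank, $A^m=\{a^m:a\in A\}$ has finite index. The subgroup $H$ generated by all $m$-th powers in $\Gamma$ lies between $A^m$ and $A$. So $H$ is a finite union of translates of the definable set $\{\gamma^m:\gamma\in\Gamma\}$, and is therefore FA-presentable. By Theorem A, it is of algebraic type. ∎

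## 8. Proof of Theorem C

We use two classical results.

- **Jordan–Zassenhaus** [25, Theorem 26.4]. An order in a finite-dimensional semisimple $\mathbb Q$-algebra has only finitely many isomorphism classes of modules that are $\mathbb Z$-free of a given finite rank.
- **Grunewald, Segal** [9, 10]. Simultaneous conjugacy of tuples of integer matrices under $\mathrm{GL}_n(\mathbb Z)$ is decidable. Hence isomorphism of such modules is decidable.

A related isomorphism problem, for stationary dimension groups, was solved in [3].

The field $\mathbb Q_p\cap\overline{\mathbb Q}$ and its valuation are computable. An element is specified by its minimal polynomial and a sufficiently accurate $p$-adic approximation. The factorization $\chi^+\chi^0$ is computable by Hensel's lemma.

We specify a group of algebraic type by the data $(\Lambda,(D_p))$ of (5). From these we compute the matrices in (1), as in (P3). Conversely, given the matrices, we put $D_p=\ker A_p$ and search for a lattice that satisfies (5). Images are computed from the first description, and intersections with rational subspaces from the second. Direct sums are computable, and membership and inclusion are decidable.

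**Step 1: reduction to groups of algebraic type.** Compute $M$ and $F$ by Proposition 4. Put the relation matrix of $M$ in Smith normal form over $\mathbb Q[t]$, and invert the finitely many primes needed. This gives $N$ and an explicit isomorphism
$$M\otimes\mathbb Z[1/N]\cong\bigoplus_i\mathbb Z[1/N][t]/(f_i),\qquad f_i\text{ monic}.$$
We obtain $V$, $t$, $\Lambda$ and $\bar F$, and hence $H$, as in §6.2. Enlarge $N$ so that the finitely generated $\mathbb Z[1/N]$-module $G\otimes\mathbb Z[1/N]$ is torsion-free. Then $G$ has $p$-torsion only for $p\mid N$.

By (6), the number of Prüfer $p$-summands of $G$ is $c_p=\dim(V_p^+\cap\mathbb Q_p\bar F)$. The subgroups
$$S_j=\{x\in p^jG:px=0\}$$
are definable. So we can compute the $\mathbb F_p$-dimensions of $S_j$ and $S_j/S_{j+1}$, whether finite or infinite. The latter dimension is the number of summands $\mathbb Z/p^{j+1}$ in $B$. We compute these until $\dim S_j=c_p$, after which they all vanish. This determines $B\oplus C$.

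It remains to decide whether two groups $H\subseteq V$ and $H'\subseteq V'$ of algebraic type are isomorphic.

**Step 2: reduction to a semisimple algebra.** By (5),
$$\operatorname{Hom}(H,H')=\{g\in\operatorname{Hom}(V,V'):\ gD_p\subseteq D'_p\text{ for all }p,\ \ g\Lambda\subseteq H'\}.$$
The first condition defines a computable rational subspace. The second defines a finite power of $H'$. So $\operatorname{Hom}(H,H')$ is a computable group of algebraic type that spans this subspace.

An isomorphism requires that $\dim V=\dim V'$, that $\dim D_p=\dim D'_p$ for all $p$, and that the determinant does not vanish identically on this subspace. If these conditions hold, use an invertible member of the subspace to identify $V'$ with $V$ and $D'_p$ with $D_p$.

Now $E=\operatorname{End}H$ and $I=\operatorname{Hom}(H,H')$ are commensurable by (P1), and they span the same algebra $\mathcal A$. In particular, $I$ is a finitely generated right $E$-module. Compute the Jacobson radical $J$ of $\mathcal A$, and use bars for images modulo $J$.

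*Claim. If $H\cong H'$, then $\bar I=\bar g\bar E$ for some $g\in I$, and every such $g$ satisfies $gH=H'$.*

To see this, let $h$ be an isomorphism. Then $I=hE$, which gives existence. Suppose $g=he$ with $e\in E$ and $\bar g\bar E=\bar I$. Then $\bar e\bar E=\bar E$, so $ee'=1-z$ with $e'\in E$ and $z\in E\cap J$. Since $z$ is nilpotent, $1-z$ is a unit of $E$. Hence $eH=H$ and $gH=H'$.

So it suffices to decide whether $\bar I$ is a cyclic $\bar E$-module. If it is not, then $H\not\cong H'$. If it is, we find $g$ by search and test whether $gH=H'$.

**Step 3: deciding cyclicity.** Let $O$ be the image of $\mathcal A\cap\operatorname{End}\Lambda$. This is an order of the semisimple algebra $\bar{\mathcal A}$, and $O\subseteq\bar E\subseteq O[1/n]$ for a computable integer $n$.

Form a graph whose vertices are the lattices $L\subset\bar{\mathcal A}$ with $LO=L$. Join $L$ and $L'$ when
$$L\bar E=L'\bar E,\qquad nL\subseteq L',\qquad nL'\subseteq L.$$
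Each vertex has a finite, computable set of neighbours.

Two vertices are connected exactly when $L\bar E=L'\bar E$. Indeed, if this equality holds, then $L'\subseteq L[1/n]$. So the lattices $L+n^jL'$, for $j=0,1,\dots$, form a path from $L+L'$ to $L$. Symmetrically, $L+L'$ is connected to $L'$.

The units of $\bar{\mathcal A}$ act on the graph by left multiplication. Their orbits are the isomorphism classes of the vertices as right $O$-modules. By the two results quoted above, there are finitely many orbits, and we can decide whether two vertices lie in the same one.

Find by search a vertex $L_0$ with $L_0\bar E=\bar I$. Explore the graph from $L_0$, keeping one vertex from each orbit encountered. This terminates and lists all orbits that meet the component of $L_0$.

Any generator $x$ of $\bar I$ is a unit of $\bar{\mathcal A}$, since $\bar I$ spans that algebra. For a unit $x$, we have $\bar I=x\bar E$ exactly when $xO$ lies in the component of $L_0$. So $\bar I$ is cyclic exactly when the orbit of $O$ is on the list. ∎

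## 9. Proof of Theorem F

In this section labellings are arbitrary. By Rabin's theorem [24], regular relations are recognized by nondeterministic tree automata, which we take with the parity condition. Suppose that $\nu$ maps $X$ onto an ordered field and is an $\omega$-tree-automatic presentation.

**Step 1.** *There is a bound $b\geq1$ with the following property. If some context at $w$ gives infinitely many values as the subtree varies, then every subtree at $w$ gives at most $b$ values as the context varies.*

Suppose that the values $y_j=\nu(c[s_j])$, for $j\in\mathbb N$, are distinct. Suppose also that there are sufficiently many distinct values $x_i=\nu(c_i[s])$, with all contexts at $w$.

Colour $(i,j)$ by a rectangle of addition that contains a triple $(c_i[s],c[s_j],z)$, and by whether $x_i+y_j=0$. The number of colours is bounded independently of $w$. By the bipartite Ramsey theorem, there is a monochromatic $m\times n$ subgrid, where $m,n$ come from Lemma 1 for the *multiplicative* group of the field. No $x_i+y_j$ vanishes on this subgrid, since the $y_j$ are distinct.

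Let $R\times R'$ be the rectangle of the subgrid. Choose $c'_i$ and $s'_j$ with $(c_i,c,c'_i)\in R$ and $(s,s_j,s'_j)\in R'$. Then $\nu(c'_i[s'_j])=x_i+y_j$. Lemma 1 gives $i\ne i'$ and $j\ne j'$ with
$$(x_i+y_j)(x_{i'}+y_{j'})=(x_i+y_{j'})(x_{i'}+y_j).$$
So $(x_i-x_{i'})(y_j-y_{j'})=0$, a contradiction.

**Step 2.** Call $w$ *rich* if some context at $w$ gives infinitely many values. The root is rich. We show that every rich position has a rich child.

As $c$ ranges over the contexts at a position $v$, only finitely many partial equivalence relations $\nu(c[s])=\nu(c[s'])$ occur, because equality is a finite union of rectangles. If $v$ is not rich, each has finitely many classes. Refining these classes and the complements of the domains gives a finite partition of all subtrees. Replacing the subtree at $v$ within its class preserves both membership in $X$ and the value.

Suppose neither child of $w$ is rich. For a fixed context at $w$, the value then depends only on the label at $w$ and the classes of the two subtrees. So $w$ is not rich.

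Thus there is an infinite branch $\varepsilon=w_0,w_1,\dots$ of rich positions. By Step 1,

$$\text{trees in }X\text{ with a common subtree at some }w_n\text{ take at most }b\text{ values.}\tag{8}$$

**Step 3.** We contradict (8) using the order. This step adapts the shuffling arguments of [12, 2].

For $m<n$, let the *segment* $[m,n)$ be $w_m\mathbb T\setminus w_n\mathbb T$. Fix a parity automaton for $\le$. The *type* of a pair of trees on this segment is the set of triples $(q,r,q')$ for which there is a partial run such that:

- the states at $w_m$ and $w_n$ are $q$ and $q'$;
- the least priority on $w_m,\dots,w_{n-1}$ is $r$;
- every infinite branch inside the segment is accepting.

Types form a finite semigroup under concatenation. Whether a pair is accepted depends only on its sequence of types in any factorization into segments.

Put $L=b+3$. Start with sufficiently many trees of distinct values. Apply Ramsey's theorem first to the cut points and then to the trees. We obtain trees $x_1,\dots,x_L$ of distinct values, cut points $0<n_0<n_1<\cdots$, and types $s,d,e,f$ such that:

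- on every segment $[n_l,n_{l'})$, the pair $(x_i,x_j)$ has type $e$, $d$ or $f$ according as $i<j$, $i=j$ or $i>j$;
- on every segment $[0,n_l)$, every pair $(x_i,x_i)$ has type $s$.

Thus $d,e,f$ are idempotent and $sd=s$.

Fix $h$ with $1<h<L$. For $\alpha\in\{1,\dots,L\}^{\mathbb N}$, let $z_\alpha$ agree with $x_h$ on $[0,n_0)$ and with $x_{\alpha(l)}$ on $[n_l,n_{l+1})$. The pair $(z_\alpha,z_\alpha)$ has type sequence $s,d,d,\dots$, as does $(x_h,x_h)$. So $z_\alpha\in X$.

*Changing one entry of $\alpha$ does not change $\nu z_\alpha$.* A single change gives a pair with type sequence $s,e,d,d,\dots$ in one order and $s,f,d,d,\dots$ in the other. Any two of the sequences $2^i1^\omega$, for $0\le i\le b$, give these same type sequences. If a single change altered the value, these $b+1$ sequences would give distinct values, contrary to (8).

*If $\alpha(l)<\beta(l)$ for even $l$ and $\alpha(l)>\beta(l)$ for odd $l$, then $\nu z_\alpha=\nu z_\beta$.* Let $\alpha'$ be $\alpha$ with its entry at 0 changed to $\beta(0)$. Since $sd=s$, both $(z_{\alpha'},z_\beta)$ and $(z_\beta,z_\alpha)$ have type sequence $s,f,e,f,e,\dots$. Also $\nu z_{\alpha'}=\nu z_\alpha$. Hence $\nu z_\alpha\le\nu z_\beta$ if and only if $\nu z_\beta\le\nu z_\alpha$. As the order is total, the two values are equal.

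Apply this with $\beta=(L,1,L,1,\dots)$, first to $\alpha=h^\omega$ and then to $\alpha=2^\omega$. It follows that $x_h$ has the same value as the tree that agrees with $x_h$ on $[0,n_0)$ and with $x_2$ on $w_{n_0}\mathbb T$. As $h$ ranges over $2,\dots,L-1$, these trees have a common subtree at $w_{n_0}$ and take $b+1$ distinct values. This contradicts (8).

Finally, the order of $\mathbb R$ is definable from addition and multiplication. So $(\mathbb R,+,\cdot)$ is not $\omega$-tree-automatic. ∎

## References

1. F. Abu Zaid, *Algorithmic Solutions via Model Theoretic Interpretations*, PhD thesis, RWTH Aachen, 2016.
2. F. Abu Zaid, E. Grädel, Ł. Kaiser, The field of reals is not ω-automatic, STACS 2012.
3. O. Bratteli, P. Jorgensen, K. H. Kim, F. Roush, Decidability of the isomorphism problem for stationary AF-algebras and the associated ordered simple dimension groups, *Ergodic Theory Dynam. Systems* 21 (2001).
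4. G. Braun, L. Strüngmann, Breaking up finite automata presentable torsion-free abelian groups, *Internat. J. Algebra Comput.* 21 (2011).
5. A. J. Cain, N. Ruškuc, Unary FA-presentable binary relations: transitivity and classification results, arXiv preprint, 2013.
6. T. Colcombet, C. Löding, Transforming structures by set interpretations, *Log. Methods Comput. Sci.* 3 (2007).
7. C. Frougny, Representations of numbers and finite automata, *Math. Systems Theory* 25 (1992).
8. L. Fuchs, *Infinite Abelian Groups* I, II, Academic Press, 1970, 1973.
9. F. Grunewald, Solution of the conjugacy problem in certain arithmetic groups, in *Word Problems II*, North-Holland, 1980.
10. F. Grunewald, D. Segal, Some general algorithms. I: Arithmetic groups, *Ann. of Math.* 112 (1980).
11. S. Jain, B. Khoussainov, F. Stephan, D. Teng, S. Zou, Semiautomatic structures, *Theory Comput. Syst.* 61 (2017).
12. Ł. Kaiser, S. Rubin, V. Bárány, Cardinality and counting quantifiers on omega-automatic structures, STACS 2008.
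13. B. Khoussainov, A. Nerode, Automatic presentations of structures, LNCS 960, 1995.
14. B. Khoussainov, A. Nerode, Open questions in the theory of automatic structures, *Bull. EATCS* 94 (2008).
15. B. Khoussainov, A. Nies, S. Rubin, F. Stephan, Automatic structures: richness and limitations, *Log. Methods Comput. Sci.* 3 (2007).
16. B. Khoussainov, S. Rubin, F. Stephan, Definability and regularity in automatic structures, STACS 2004.
17. D. Kuske, J. Liu, M. Lohrey, The isomorphism problem on classes of automatic structures, LICS 2010; arXiv:1001.2086.
18. D. Kuske, T. Weidner, Size and computation of injective tree automatic presentations, MFCS 2011.
19. A. Nies, Describing groups, *Bull. Symbolic Logic* 13 (2007).
20. A. Nies, P. Semukhin, Finite automata presentable abelian groups, *Ann. Pure Appl. Logic* 161 (2009).
21. A. Nies, F. Stephan, Word automatic groups of nilpotency class 2, arXiv:2302.12446.
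22. A. Nies, R. M. Thomas, FA-presentable groups and rings, *J. Algebra* 320 (2008).
23. G. P. Oliver, R. M. Thomas, Automatic presentations for finitely generated groups, STACS 2005.
24. M. O. Rabin, Decidability of second-order theories and automata on infinite trees, *Trans. Amer. Math. Soc.* 141 (1969).
25. I. Reiner, *Maximal Orders*, Academic Press, 1975.
26. T. Tsankov, The additive group of the rationals does not have an automatic presentation, *J. Symbolic Logic* 76 (2011); arXiv:0905.1505.
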